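\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\OF}{{\mathcal O_F}}
\newcommand{\pp}{\mathfrak p}
\newcommand{\Op}{{\mathcal O_{(\pp)}}}
\newcommand{\Fp}{{\mathbb F_\pp}}
\newcommand{\FF}{\overline{\mathbb F}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\one}{\mathbf 1}
\newcommand{\HH}{\mathrm H}
\newcommand{\M}{\mathrm M}
\newcommand{\h}{\mathrm h}
\newcommand{\DM}{\mathbf{DM}}
\newcommand{\DMgm}{\mathbf{DM}_{\mathrm{gm}}}
\newcommand{\DMab}{\mathbf{DM}^{\mathrm{ab}}}
\newcommand{\Rig}{\mathbf{RigDA}(\Cp)}
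\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Dpst}{D_{\mathrm{pst}}}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\IHom}{\underline{\operatorname{Hom}}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\CH}{\mathrm{CH}}

\begin{document}

\title{$f$-cohomology without a motivic $t$-structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Beilinson's integral part of motivic cohomology equals the finite part of Bloch and Kato for all abelian varieties and all products of curves over a number field, and more generally for varieties of abelian type. This holds in every degree and weight, and the crystalline conditions are included. For mixed motives of abelian type we construct the intermediate extension to the ring of integers and show that it computes $f$-cohomology. For arbitrary motives the same results follow from the Beilinson--Parshin conjecture over finite fields alone. Conversely, the equality of the two parts for all varieties implies that every geometric motive over a finite field is Schur-finite.
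\end{abstract}

This paper compares the two definitions of $f$-cohomology with each other and with the cohomology of an intermediate extension, without assuming an abelian category of mixed motives. Let $X$ be smooth and projective over a number field $F$, and let $i<2n$. Beilinson's conjectures on $L$-values involve the subspace $\HH^i(X,n)_\OF\subset \HH^i(X,n)=K_{2n-i}(X)^{(n)}_\Q$ of classes that extend to a regular proper model \cite{BeiNotes}. Scholl \cite{SchollI} defined this subspace also when no such model is available. Bloch and Kato \cite{BK} use instead the subspace $\HH^i_f(X,n)$, which is cut out by one condition for each prime $\pp$ of $F$ and each prime number $\ell$: the $\ell$-adic Abel--Jacobi class must be unramified at $\pp$ if $\pp\nmid\ell$, and crystalline at $\pp$ if $\pp\mid\ell$. It is conjectured that the two subspaces are equal, and that the condition at $(\pp,\ell)$ does not depend on $\ell$ \cite[Conj.~1.2]{SchollII}.

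Following an idea of Huber, Scholbach \cite[Theorems 6.8, 6.11, 6.13]{Scholbach} identified both subspaces with the group $\HH^0(\OF,\eta_{!*}\h^{i-1}(X)(n)[1])$, where $\eta_{!*}$ is an intermediate extension from $F$ to $\OF$. He assumes motivic $t$-structures over $F$, $\OF$ and the residue fields, together with their expected exactness properties, weights and cohomological dimensions. He also leaves out the conditions at $\pp\mid\ell$.

Our main results (Theorems \ref{local}, \ref{mixed}, \ref{models}) remove these assumptions for motives of abelian type, that is, for the thick subcategory of $\DMgm(F)$ generated by Tate twists of products of curves. They also cover the conditions at $\pp\mid\ell$. For such motives we prove the following.
\begin{enumerate}
\item The Bloch--Kato condition at $(\pp,\ell)$ is independent of $\ell$, the case $\pp\mid\ell$ included.
\item If the realization of $M$ is concentrated in degree $0$, then $\eta_{!*}M[1]$ exists in $\DMgm(\OF)$, it is functorial in $M$, and
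\[\HH^0(\OF,\eta_{!*}M[1])\cong\HH^1_f(F,M).\]
\item If $X$ is smooth, projective and of abelian type, and $i<2n$, then
\[\HH^i_f(X,n)=\HH^i(X,n)_\OF=\operatorname{im}\big(\HH^i(\cX,n)\to\HH^i(X,n)\big)\]
for every proper model $\cX$, regular or not.
\end{enumerate}
For $i=2n$, every homologically trivial cycle on such an $X$ extends to any proper model by a class whose restriction to each closed fiber is zero in motivic cohomology.

For arbitrary motives and varieties we prove (1)--(3) under one hypothesis, the conjecture of Beilinson and Parshin over finite fields. Neither the Tate conjecture, nor the monodromy-weight conjecture, nor any conjecture in characteristic $0$ is then needed. We cannot remove this last hypothesis, and Theorem \ref{converse} explains the difficulty. If $\HH^i_f(X,n)\subset\HH^i(X,n)_\OF$ holds for all $X$, even just for $i=2n-1$, then all geometric motives over finite fields are Schur-finite, and all smooth complete intersections over finite fields have finite-dimensional motives.

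The closest earlier result is Scholl's \cite[Theorem~1.1]{SchollII}. For a product of $d$ curves and $n\ge d$, he shows that the integral classes are exactly those satisfying the conditions at $\pp\nmid\ell$. Jannsen deduced the same statement for general $X$ from the local invariant cycle conjecture and his generalization of the Tate conjecture \cite[\S2]{SchollII}. At $\pp\mid\ell$, Nizio{\l} \cite{Niziol} and Sato \cite{Sato} showed under additional hypotheses that integral classes are crystalline. Intermediate extensions have been constructed for Artin--Tate motives by Scholbach \cite{ScholbachAT} and, by means of weight structures, for Chow motives of abelian type by Wildeshaus \cite{Wildeshaus}. Bondarko \cite{BonRel} described the integral part in terms of weight structures. Extensions of homologically trivial cycles on abelian varieties were constructed by K\"unnemann \cite{Kuennemann} for the purposes of height pairings.

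Our proofs rest on a dichotomy that holds for all motives. Restrict a class $x$ to the punctured neighborhood of $\pp$. Either the result is numerically trivial, or the Kummer class of the residue characteristic $p$ factors through $x$ in the category of rigid analytic motives. In the second case $x$ is not crystalline. In the first case, if the motive is of abelian type, the restriction is zero. This last step uses a theorem of Kahn \cite{Kahn} and the Tate conjecture for abelian varieties over finite fields, which was proved in the recent preprint \cite{OpenAI}. That preprint enters only through Theorem \ref{tate}, and it is not needed for motives built from elliptic curves.

Sections \ref{s1} and \ref{s2} collect what we need about geometric motives and their realizations. Section \ref{s3} recalls rigid analytic motives, following Ayoub, Binda, Gallauer and Vezzani. Section \ref{s4} treats motives over finite fields, and Section \ref{s5} constructs $\eta_{!*}$. The comparison theorems and the converse are proved in Section \ref{s6}.

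\section{Geometric motives}\label{s1}

Throughout, $\pp$ is a finite prime of $F$, with local ring $\Op$, residue field $\Fp$ and residue characteristic $p$. We write $i_\pp$ for the inclusion of this point and $\eta$ for that of the generic point of $\Spec\OF$.

Let $\DM(S)$ be the category of motives over $S$ with rational coefficients, and $\DMgm(S)$ its subcategory of compact objects. We use the six functors, localization, absolute purity, Verdier duality and continuity, all of which are established in \cite{CD}. For $f:X\to S$ put $\M(X)=f_*\one$. We write $\HH^a(S,M)=\Hom(\one,M[a])$ and $\HH^i(X,n)=\HH^i(X,\one(n))$. For regular $X$ the latter is $K_{2n-i}(X)_\Q^{(n)}$. Over a field, geometric motives are dualizable.

The functor
\[\chi_\pp:=i_\pp^*\eta_*:\DMgm(F)\to\DMgm(\Fp)\]
can be computed over $\Op$, where $\eta$ is an open immersion. It is exact and lax monoidal. For $x\in\HH^0(F,M)$ let $\chi_\pp(x)\in\HH^0(\Fp,\chi_\pp M)$ be the result of applying $i_\pp^*$ to the adjoint map $\one\to\eta_*M$.

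A \emph{model} of $M\in\DMgm(F)$ is an object $\cM\in\DMgm(\OF)$ with an isomorphism $\eta^*\cM\cong M$. By continuity, models exist, and every model is dualizable over a dense open subscheme. Localization and continuity give distinguished triangles
\begin{gather}
i_\pp^*\cM\to\chi_\pp M\to i_\pp^!\cM[1],\label{loc}\\
\textstyle\bigoplus_\pp i_{\pp*}i_\pp^!\cM\to\cM\to\eta_*M.\label{glob}
\end{gather}
For $\cM=\one(1)[1]$, triangle \eqref{loc} reads
\begin{equation}\label{unit}
\one(1)[1]\to\chi_\pp(\one(1)[1])\xrightarrow{\ \partial\ }\one .
\end{equation}
All groups $\HH^a(\Fp,\one(1))$ vanish. Hence \eqref{unit} splits, and $\partial$ is bijective on $\HH^0$. If $\cM$ is dualizable near $\pp$, the projection formula therefore shows that \eqref{loc} splits, with
\begin{equation}\label{smooth}
i_\pp^!\cM\cong i_\pp^*\cM(-1)[-2],\qquad \chi_\pp M\cong i_\pp^*\cM\oplus i_\pp^*\cM(-1)[-1].
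\end{equation}
Let $\kappa:\one\to\one(1)[1]$ be the class of $p\in F^\times\otimes\Q$. It does not come from $\mathcal O_{(\pp)}^\times\otimes\Q$, so $\partial\chi_\pp(\kappa)\neq0$.

\begin{lemma}\label{lift}
Let $x\in\HH^0(F,M)$ satisfy $\chi_\pp(x)=0$ for all $\pp$, and let $\cM$ be any model of $M$. Then $x$ lifts to a class $\tilde x\in\HH^0(\OF,\cM)$ with $i_\pp^*\tilde x=0$ for all $\pp$.
\end{lemma}

\begin{proof}
Choose a dense open $j:U\to\Spec\OF$ over which $\cM$ is dualizable. Since $j_!j^*\cM$ maps to $\cM$, we may assume $\cM=j_!j^*\cM$. By \eqref{glob}, the obstruction to lifting $x$ lies in $\bigoplus_\pp\HH^1(\Fp,i_\pp^!\cM)$. Its components are the images of the $\chi_\pp(x)$ under \eqref{loc}, so a lift $\tilde x$ exists. For $\pp\notin U$ we have $i_\pp^*\cM=0$. For $\pp\in U$, the split monomorphism $i_\pp^*\cM\to\chi_\pp M$ sends $i_\pp^*\tilde x$ to $\chi_\pp(x)=0$.
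\end{proof}

\begin{lemma}\label{duality}
For $M\in\DMgm(F)$ the pairing
\[\chi_\pp M\otimes\chi_\pp(M^\vee(1)[1])\to\chi_\pp(\one(1)[1])\xrightarrow{\ \partial\ }\one\]
identifies the second factor with the dual of the first.
\end{lemma}

\begin{proof}
Work over $\Op$, and apply $\IHom(\eta_*M,-)$ to the triangle $\one(1)[1]\to\eta_*\one(1)[1]\to i_{\pp*}\one$. Verdier duality and adjunction turn the result into
\[\eta_!M^\vee(1)[1]\to\eta_*M^\vee(1)[1]\to i_{\pp*}(\chi_\pp M)^\vee.\]
After applying $i_\pp^*$, the first term vanishes and the second map is adjoint to the pairing.
\end{proof}

We call a morphism $y:\one\to B$ in $\DMgm(\Fp)$ \emph{numerically trivial} if $ry=0$ for all $r:B\to\one$. As $\operatorname{End}(\one)=\Q$, this says that $y$ is not a split monomorphism. For cycles on a smooth projective variety it is the usual notion.

\section{Realizations}\label{s2}

Over bases on which $\ell$ is invertible, the $\ell$-adic realization $M\mapsto M_\ell$ of geometric motives commutes with the six functors \cite{AyEt,CDet}. For $M\in\DMgm(F)$ let $V_\ell^a(M)$ be the $a$-th cohomology of $M_\ell$, viewed as a Galois representation. Its dimension is independent of $\ell$, by comparison with the Betti realization. It is potentially semistable at the primes above $\ell$ \cite[\S4]{DN}.

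For $x:\one\to M$ choose a distinguished triangle $E_x\to\one\xrightarrow{x}M$. It gives an exact sequence
\[0\to V_\ell^{-1}(M)\to V_\ell^0(E_x)\to\Q_\ell\to V_\ell^0(M).\]
If the last map is zero, we obtain an extension of $\Q_\ell$ by $V_\ell^{-1}(M)$. Its class is the Abel--Jacobi class of $x$.

\begin{definition}
The class $x$ is \emph{finite at $(\pp,\ell)$} if the last map above is zero and the Abel--Jacobi class restricts to an element of the Bloch--Kato subspace $\HH^1_f(F_\pp,V_\ell^{-1}(M))$ of \cite[\S3]{BK}. We write $\HH^a_f(F,M)\subset\HH^0(F,M[a])$ for the classes that are finite at all $(\pp,\ell)$, and $\HH^i_f(X,n)=\HH^i_f(F,\M(X)(n))$.
\end{definition}

Morphisms of motives preserve finiteness. For $X$ smooth and projective and $i\neq2n$, the first requirement is automatic by weights, so $\HH^i_f(X,n)$ is the group of the introduction.

\begin{lemma}\label{criterion}
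\begin{enumerate}
\item[(a)] For $\ell\ne p$, the class $x$ is finite at $(\pp,\ell)$ if and only if $\chi_\pp(x)$ induces zero on the geometric stalks of the $\ell$-adic realizations.
\item[(b)] The class $x$ is finite at $(\pp,p)$ if and only if $\Dpst(V^0_p(E_x))^{N=0}\to\Dpst(\Q_p)$ is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $I$ be the inertia group. Finiteness means that $V^0_\ell(E_x)^I\to\Q_\ell$ is surjective. The geometric stalk of $(\chi_\pp M)_\ell$ is $\RG(I,M_\ell)$, so $\chi_\pp(x)$ realizes to zero if and only if $\HH^0(I,(E_x)_\ell)\to\Q_\ell$ is surjective. The two conditions agree: $I$ has $\ell$-cohomological dimension one, so $\HH^0(I,(E_x)_\ell)$ surjects onto $V^0_\ell(E_x)^I$.

(b) Finiteness means that $D_{\mathrm{crys}}(V_p^0(E_x))\to D_{\mathrm{crys}}(\Q_p)$ is surjective. Now $D_{\mathrm{crys}}$ is the space of Galois invariants of $\Dpst^{N=0}$. Taking invariants is exact, because the action is discrete. This gives one implication. The other holds because $\Dpst(\Q_p)$ has dimension one over $\Q_p^{\mathrm{nr}}$.
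\end{proof}

The class $\kappa$ is not finite at $(\pp,p)$, since $\HH^1_f(F_\pp,\Q_p(1))$ is spanned by the Kummer classes of units \cite[Example~3.9]{BK}.

\section{Interlude: Rigid analytic motives}\label{s3}

Fix an embedding $F\subset\Cp$ inducing $\pp$, and let $\FF$ be the residue field of $\Cp$. Let $\Rig$ be the category of compact rigid analytic motives over $\Cp$ with rational coefficients. We use the following facts; (R2) and (R3) are needed only for Theorem \ref{converse}.

\begin{itemize}
\item[(R1)] There are exact monoidal functors $(-)^\an:\DMgm(F)\to\Rig$ and $\xi:\DMgm(\FF)\to\Rig$, given by analytification and by Raynaud's generic fiber. We also apply $\xi$ to motives over $\Fp$, after base change. For a smooth $\Op$-scheme, the generic fiber of its formal completion maps to the analytification of its generic fiber. These maps induce a monoidal natural transformation $\theta:\xi i_\pp^*\to(\eta^*-)^\an$ on $\DMgm(\Op)$. See \cite[\S\S2.2, 3.1, 3.8]{AGV}.
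\item[(R2)] There is a monoidal equivalence $A\mapsto(\Psi A,N)$ between $\Rig$ and the stable $\infty$-category of pairs $(B,\,N:B\to B(-1))$ with $B\in\DMgm(\FF)$. On a tensor product the operator is $N\otimes1+1\otimes N$. The functor $\xi$ corresponds to $B\mapsto(B,0)$. See \cite[Theorem~1.3 and \S2]{BGV}.
\item[(R3)] As a thick subcategory, $\Rig$ is generated by the Tate twists of the motives of smooth projective algebraic varieties over $\Cp$ \cite[Th\'eor\`eme~2.5.35]{AyRig}, \cite{Vezzani}. In a smooth projective family over a smooth base $T$, the rigid analytic motive of the fiber is locally constant on $T(\Cp)$ \cite[Theorem~2.8.15]{AGV}.
\end{itemize}

For $w\in\HH^0(\Fp,\chi_\pp M)$ put $w^\an=\theta_{\eta_*M}\circ\xi(w):\one\to M^\an$. Since $\theta$ is natural and monoidal, this is natural in $M$, and
\begin{equation}\label{mult}
\chi_\pp(x)^\an=x^\an,\qquad (w\cdot w')^\an=w^\an\otimes w'^{\,\an}.
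\end{equation}
Here $w\cdot w'$ is the product given by the lax monoidal structure of $\chi_\pp$.

The next proposition assembles known comparison theorems. Let $\mathcal E\subset\DMgm(F)$ be the thick subcategory generated by the homological motives $\M(X)^\vee$ of smooth varieties. For any geometric $M$ we have $M(r)\in\mathcal E$ for $r\gg0$.

\begin{proposition}\label{HK}
There is an additive functor $\mathbf D$ from $\Rig$ to $\breve\Q_p$-vector spaces with an endomorphism $N$, and an $N$-equivariant isomorphism
\[\mathbf D(M^\an)\cong\Dpst(V_p^0(M))\otimes_{\Q_p^{\mathrm{nr}}}\breve\Q_p\]
that is natural in $M\in\mathcal E$.
\end{proposition}

\begin{proof}
The overconvergent Hyodo--Kato cohomology of Colmez and Nizio{\l} factors through $\Rig$; see \cite[\S3]{BKV} and \cite[\S4]{BGV}. Let $\mathbf D$ be the dual of its $\HH^0$. For smooth $X/F$ write $\overline X=X_{\overline\Q_p}$. There are $N$-equivariant quasi-isomorphisms, functorial in $X$,
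\[\RG_{\mathrm{HK}}(X^\an_{\Cp})\simeq\RG_{\mathrm{HK}}(\overline X)\otimes\breve\Q_p,\qquad
\RG_{\mathrm{HK}}(\overline X)\otimes B_{\mathrm{st}}\simeq\RG_{\text{\'et}}(\overline X,\Q_p)\otimes B_{\mathrm{st}}.\]
The first is \cite[Theorem~1.4]{Shao}. (The overconvergent and the rigid analytic theory agree on the partially proper space $X^\an_{\Cp}$ \cite{CN}.) The second is Beilinson's Galois-equivariant period map \cite{BeiCrys}.

Isomorphisms between such presheaves on smooth varieties extend to the functors they induce on effective geometric motives. By Voevodsky's cancellation theorem, these motives form the full subcategory $\mathcal E$. The extension of the period map identifies the Hyodo--Kato realization with $\Dpst$ of the \'etale realization \cite[\S4]{DN}.
\end{proof}

\begin{lemma}\label{transfer}
Let $x:\one\to M$ and $x':\one\to M'$ be morphisms in $\DMgm(F)$. Suppose that $x'^{\,\an}=u\circ x^\an$ for some morphism $u:M^\an\to M'^{\,\an}$. If $x$ is finite at $(\pp,p)$, then so is $x'$.
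\end{lemma}

\begin{proof}
The composite of $E_x^\an\to\one$ with $x'^{\,\an}$ is zero, so this map factors through $E_{x'}^\an\to\one$. Twist so that $E_x$, $E_{x'}$ and $\one$ lie in $\mathcal E$, and apply $\mathbf D(-)^{N=0}$. Tate twists do not change $\Dpst$ as a vector space with operator $N$. The claim now follows from Proposition \ref{HK} and Lemma \ref{criterion}(b).
\end{proof}

\section{Motives over finite fields}\label{s4}

Let $k$ be a finite field of characteristic $p$. A smooth projective $k$-scheme $Y$ has property (BP) if rational and numerical equivalence agree on $Y$ with rational coefficients, and $K_m(Y)_\Q=0$ for $m>0$. The \emph{Beilinson--Parshin conjecture} asserts this for all $Y$.

\begin{lemma}\label{semisimple}
Let $\cY$ be a class of smooth projective $k$-schemes with property (BP) that contains $\Spec k$ and is closed under products. Let $\cS\subset\DMgm(k)$ be the thick subcategory generated by the $\M(Y)(n)$, for $Y\in\cY$ and $n\in\mathbb Z$. Let $\cS^a\subset\cS$ consist of the objects whose $\ell$-adic realization is concentrated in degree $a$, where $\ell\ne p$.
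\begin{enumerate}
\item[(a)] A numerically trivial morphism $\one\to B$ with $B\in\cS$ is zero.
\item[(b)] The category $\cS^a$ does not depend on $\ell$. Every $B\in\cS$ is a finite sum $\bigoplus B^a$ with $B^a\in\cS^a$, and $\Hom(\cS^a,\cS^b)=0$ for $a\ne b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the category of direct summands of finite sums of motives $\M(Y)(n)[2n]$. By duality and (BP), we have $\Hom(A,A'[m])=0$ for $A,A'\in\mathcal A$ and $m\neq0$, and $\mathcal A$ is a full subcategory of numerical motives. By \cite{Jannsen} it is semisimple. Any morphism between shifts of simple objects is therefore zero or invertible. It follows that the finite sums of such shifts form a thick subcategory, which must be $\cS$. As $\one$ is simple, every nonzero map $\one\to B$ splits. This proves (a).

The K\"unneth projectors of $Y$ are polynomials in Frobenius that do not depend on $\ell$ \cite{KM}. Since rational and homological equivalence agree, they define central idempotents on every object of $\mathcal A$. Hence the realization of a simple object is nonzero and sits in a single degree, independent of $\ell$. This proves (b).
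\end{proof}

\begin{definition}
For a perfect field $L$, let $\cY^{\mathrm{ab}}(L)$ be the class of finite disjoint unions of schemes $C_1\times_{L'}\dots\times_{L'}C_d$. Here $d\ge0$, the extension $L'/L$ is finite, and the $C_a$ are smooth projective geometrically connected curves over $L'$. The thick subcategory generated by the Tate twists of their motives is denoted $\DMab(L)$. Its objects are the motives \emph{of abelian type}. A smooth projective variety is of abelian type if its motive is a direct summand of a finite sum of motives $\M(Y)(n)[2n]$ with $Y\in\cY^{\mathrm{ab}}(L)$.
\end{definition}

The class $\cY^{\mathrm{ab}}(L)$ is closed under products, so $\DMab(L)$ is closed under tensor products. It contains the motives of all curves, smooth or not. Abelian varieties and Fermat hypersurfaces are of abelian type.

\begin{theorem}[\cite{Kahn,Milne,OpenAI}]\label{tate}
Every $Y\in\cY^{\mathrm{ab}}(k)$ has property (BP).
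\end{theorem}

\begin{proof}
The Hodge conjecture for CM abelian varieties is proved in \cite{OpenAI}. By \cite[Theorem~7.1]{Milne}, it implies the Tate conjecture in all codimensions for abelian varieties over finite fields, and hence for products of curves. Kahn \cite{Kahn} shows that a variety of abelian type over a finite field that satisfies the Tate conjecture has property (BP).
\end{proof}

\section{Motives over number rings}\label{s5}

\subsection{Reduction of motives of abelian type}

\begin{proposition}\label{reduction}
The functor $\chi_\pp$ maps $\DMab(F)$ to $\DMab(\Fp)$.
\end{proposition}

\begin{proof}
Let $e:\Spec F'\to\Spec F$ be a finite extension. Then $M$ is a summand of $e_*e^*M$. By proper base change, $\chi_\pp e_*$ is the sum of the pushforwards of the $\chi_{\pp'}$ for $\pp'\mid\pp$. By semistable reduction, it thus suffices to treat $\M(C_1)\otimes\dots\otimes\M(C_d)$ when each curve has a regular projective model over $\Op$ whose special fiber is a reduced strict normal crossings divisor with $\Fp$-rational nodes. We use induction on $d$. The case $d=0$ is \eqref{unit}.

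Suppose that $\chi_\pp M\in\DMab(\Fp)$. Let $g:\mathcal C\to\Spec\Op$ be a model as above, with generic fiber $\eta':C\to\mathcal C$. Consider the cone of the base change map $g^*\eta_*M\to\eta'_*(M|_C)$. It vanishes where $g$ is smooth, so it is supported at the nodes. Its formation commutes with \'etale base change, and a neighborhood of each node is \'etale over $\Spec\Op[s,t]/(st-\varpi)$, where $\varpi$ is a fixed uniformizer. Hence its stalk $Q\in\DMgm(\Fp)$ at a node depends neither on the node nor on $\mathcal C$. Apply $i_\pp^*g_*$. The projection formula and proper base change give a distinguished triangle
\[\M(\mathcal C_\pp)\otimes\chi_\pp M\to\chi_\pp(\M(C)\otimes M)\to Q^{\oplus\nu},\]
where $\nu$ is the number of nodes. The first term is of abelian type.

Take first for $\mathcal C$ the blow-up of $\mathbb P^1_\Op$ at a rational point of the special fiber. Then $\nu=1$ and the middle term is $\chi_\pp M\oplus\chi_\pp M(-1)[-2]$, so $Q$ is of abelian type. The same triangle now shows that the middle term is of abelian type for every $\mathcal C$.
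\end{proof}

From now on we fix, for every $\pp$, a class $\cY_\pp$ over $\Fp$ as in Lemma \ref{semisimple}, with associated category $\cS_\pp$. We call $M\in\DMgm(F)$ \emph{admissible} if $\chi_\pp M\in\cS_\pp$ for all $\pp$. The two main cases are the following.
\begin{itemize}
\item For $\cY_\pp=\cY^{\mathrm{ab}}(\Fp)$, \emph{every motive of abelian type is admissible}, by Theorem \ref{tate} and Proposition \ref{reduction}.
\item Under the Beilinson--Parshin conjecture we may take all smooth projective schemes. Then $\cS_\pp=\DMgm(\Fp)$ by de Jong's theorem \cite{deJong}, and \emph{every geometric motive is admissible}.
\end{itemize}

\begin{remark}
The proof of Proposition \ref{reduction} also works if only curves of genus at most one are allowed. For products of such curves the Tate conjecture over finite fields is due to Spie{\ss} \cite{Spiess}. So for motives built from elliptic curves our results do not depend on \cite{OpenAI}.
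\end{remark}

\subsection{Intermediate extension}

We call $M\in\DMgm(F)$ \emph{mixed} if $V^a_\ell(M)=0$ for $a\ne0$. The construction below follows the description of intermediate extensions in \cite[\S1.4]{BBD}. It involves truncations at the closed points only.

\begin{proposition}\label{extension}
An admissible mixed motive $M$ has a model $\widetilde M$ such that
\[i_\pp^*\widetilde M\in\cS_\pp^0\quad\text{and}\quad i_\pp^!\widetilde M\in\cS_\pp^2\qquad\text{for all }\pp.\]
For any two such models $\widetilde M$, $\widetilde M'$ of motives $M$, $M'$, the map $\Hom(\widetilde M,\widetilde M')\to\Hom(M,M')$ is bijective. In particular $\widetilde M$ is unique up to unique isomorphism and functorial in $M$.
\end{proposition}

\begin{proof}
For $\ell\neq p$ the realization of $\chi_\pp M$ is $\RG(I,V^0_\ell(M))$, which lies in degrees $0$ and $1$. Hence $\chi_\pp M=B_\pp^0\oplus B_\pp^1$ with $B^a_\pp\in\cS^a_\pp$. Choose a dense open $j:U\to\Spec\OF$ and a dualizable $M_U\in\DMgm(U)$ extending $M$. Define $\widetilde M$ by the distinguished triangle
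\[\widetilde M\to j_*M_U\to\bigoplus_{\pp\notin U}i_{\pp*}B_\pp^1,\]
whose second map is adjoint to the projections $i_\pp^*j_*M_U=\chi_\pp M\to B^1_\pp$. For $\pp\notin U$ we get $i_\pp^*\widetilde M=B_\pp^0$ and $i_\pp^!\widetilde M=B^1_\pp[-1]$. For $\pp\in U$, both $i_\pp^*\widetilde M$ and $i_\pp^*\widetilde M(-1)[-1]$ are summands of $B^0_\pp\oplus B^1_\pp$, by \eqref{smooth}. This forces $i_\pp^*\widetilde M\in\cS^0_\pp$, and then $i_\pp^!\widetilde M\in\cS^2_\pp$.

Now apply $\Hom(\widetilde M,-)$ to the triangle \eqref{glob} for $\widetilde M'$. The terms adjacent to the map in the statement are $\bigoplus_\pp\Hom(i_\pp^*\widetilde M,i_\pp^!\widetilde M'[a])$ for $a=0,1$. They vanish by Lemma \ref{semisimple}(b).
\end{proof}

\begin{definition}
The \emph{intermediate extension} of $M[1]$ is $\eta_{!*}M[1]:=\widetilde M[1]$.
\end{definition}

\begin{remark}
The axioms of \cite{Scholbach} imply the Beilinson--Parshin conjecture. Under these axioms, the intermediate extension defined there has $i_\pp^*$ in degree $-1$ and $i_\pp^!$ in degree $1$, and the realizations are exact. By uniqueness it agrees with ours.
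\end{remark}

\section{$f$-cohomology}\label{s6}

\subsection{The conditions of Bloch and Kato}

\begin{theorem}\label{local}
Let $M$ be any geometric motive over $F$, let $x\in\HH^0(F,M)$, and fix $\pp$. Each of the following statements implies the next.
\begin{enumerate}
\item[(a)] $\chi_\pp(x)=0$.
\item[(b)] $x$ is finite at $(\pp,\ell)$ for every $\ell$, including $\ell=p$.
\item[(c)] $x$ is finite at $(\pp,\ell)$ for some $\ell$, possibly $\ell=p$.
\item[(d)] $\chi_\pp(x)$ is numerically trivial.
\end{enumerate}
If $\chi_\pp M\in\cS_\pp$, for example if $M$ is of abelian type, then all four are equivalent.
\end{theorem}

\begin{proof}
(a)$\Rightarrow$(b). For $\ell\ne p$ use Lemma \ref{criterion}(a). By \eqref{mult} we have $x^\an=0$, so $x^\an$ factors through the analytification of the finite class $\one\to0$. Lemma \ref{transfer} gives the case $\ell=p$.

(c)$\Rightarrow$(d). Suppose that $\chi_\pp(x)$ is not numerically trivial, so that it is a split monomorphism. Its realizations are then nonzero, and $x$ is not finite at $(\pp,\ell)$ for any $\ell\ne p$.

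To treat $\ell=p$, choose $r:\chi_\pp M\to\one$ such that $r\circ\chi_\pp(x)$ is the rational number $\partial\chi_\pp(\kappa)$. By Lemma \ref{duality}, $r$ is given by pairing with a class $w\in\HH^0(\Fp,\chi_\pp(M^\vee(1)[1]))$. Let $\mathrm{ev}:M\otimes M^\vee(1)[1]\to\one(1)[1]$ be the evaluation map. Since $\partial$ is bijective on $\HH^0$, we have
\[\mathrm{ev}\big(\chi_\pp(x)\cdot w\big)=\chi_\pp(\kappa).\]
By \eqref{mult} this gives $\mathrm{ev}^\an\circ(x^\an\otimes w^\an)=\kappa^\an$. Thus $\kappa^\an=u\circ x^\an$ for $u=\mathrm{ev}^\an\circ(\mathrm{id}\otimes w^\an)$. As $\kappa$ is not finite at $(\pp,p)$, Lemma \ref{transfer} shows that $x$ is not finite there either.

The implication (b)$\Rightarrow$(c) is trivial. If $\chi_\pp M\in\cS_\pp$, then (d)$\Rightarrow$(a) is Lemma \ref{semisimple}(a).
\end{proof}

\begin{theorem}\label{mixed}
Let $M$ be an admissible mixed motive over $F$, for example a mixed motive of abelian type. Restriction to the generic point gives natural isomorphisms
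\[\HH^0(\OF,\eta_{!*}M[1])\xrightarrow{\ \cong\ }\HH^1_f(F,M),\qquad\HH^{-1}(\OF,\eta_{!*}M[1])\xrightarrow{\ \cong\ }\HH^0(F,M).\]
\end{theorem}

\begin{proof}
By Lemma \ref{semisimple}(b), $\HH^a(\Fp,i_\pp^!\widetilde M)=0$ for $a\ne2$. So by \eqref{glob} the map $\HH^a(\OF,\widetilde M)\to\HH^a(F,M)$ is bijective for $a=0$ and injective for $a=1$. If $x\in\HH^1(F,M)$ lies in its image, then $\chi_\pp(x)$ comes from $\HH^1(\Fp,i_\pp^*\widetilde M)=0$. Conversely, if all $\chi_\pp(x)$ vanish, then $x$ lies in the image by Lemma \ref{lift}. By Theorem \ref{local}, applied to $M[1]$, the image is therefore $\HH^1_f(F,M)$.
\end{proof}

\subsection{The integral part}

Scholl's subspaces $\HH^i(X,n)_\OF$ are characterized by two properties \cite[Theorem~1.1.6]{SchollI}. They are additive and functorial for Chow correspondences. And if $X$ has a regular proper flat model $\cX$, then $\HH^i(X,n)_\OF$ is the image of $\HH^i(\cX,n)$. Below, a \emph{proper model} of $X$ is any proper $\OF$-scheme with generic fiber $X$.

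\begin{theorem}\label{models}
Let $X/F$ be smooth and projective with $\M(X)$ admissible, for example of abelian type. For $x\in\HH^i(X,n)$ the following are equivalent.
\begin{enumerate}
\item[(a)] $x\in\HH^i_f(X,n)$.
\item[(b)] For every $\pp$ there is an $\ell$ such that $x$ is finite at $(\pp,\ell)$.
\item[(c)] For every proper model $\cX$, the class $x$ extends to an element of $\HH^i(\cX,n)$ whose image in $\HH^i(\cX_\pp,n)$ is zero for all $\pp$.
\end{enumerate}
If $i<2n$, they are also equivalent to each of the following.
\begin{enumerate}
\item[(d)] $x$ extends to some proper model.
\item[(e)] $x\in\HH^i(X,n)_\OF$.
\end{enumerate}
If $i=2n$ and $X$ is of abelian type, then (a)--(c) hold if and only if $x$ is homologically trivial.
\end{theorem}

\begin{proof}
By Theorem \ref{local}, both (a) and (b) say that $\chi_\pp(x)=0$ for all $\pp$. For a proper model $\cX$, the motive $\cM=\M(\cX)(n)[i]$ is a model of $\M(X)(n)[i]$, and $i_\pp^*\cM=\M(\cX_\pp)(n)[i]$. So (a) implies (c) by Lemma \ref{lift}. Conversely, if $\tilde x$ extends $x$, then $\chi_\pp(x)$ is the image of $i_\pp^*\tilde x$. Since proper models exist, (c) implies (a), and also (d).

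Let $i<2n$ and assume (d). For $\ell\ne p$, the class $i_\pp^*\tilde x$ realizes to a Frobenius-invariant element of $\HH^i_{\text{\'et}}(\cX_\pp\otimes\FF,\Q_\ell(n))$. This group has weights at most $i-2n<0$ \cite[3.3.4]{Weil2}, so the element is zero. By Lemma \ref{criterion}(a), $x$ is finite at $(\pp,\ell)$. Thus (d) implies (b). This well-known argument does not use admissibility.

For (e) we may assume $X$ connected. By \cite{deJong} there is an alteration $\cX'\to\cX$ of a projective flat model such that $\cX'$ is regular, projective and flat over $\OF$. Let $g:X'\to X$ be its generic fiber. Then $g_*g^*x=\deg(g)\,x$, so (e) holds if and only if $g^*x$ extends to $\cX'$. Hence (c) implies (e). If (e) holds, the previous paragraph shows that $g^*x$ satisfies (b), and therefore so does $x$.

Finally let $i=2n$. Finite classes are homologically trivial by definition. Conversely, let $x$ be homologically trivial, let $\ell\ne p$, and put $V=\HH^{2n-1}_{\text{\'et}}(X_{\overline F},\Q_\ell(n))$. The obstruction to finiteness at $(\pp,\ell)$ is a Frobenius-invariant element of $\HH^1(I,V)=V_I(-1)$. The monodromy-weight conjecture holds for products of curves (see \cite[\S2]{SchollII}) and passes to direct summands, so it holds for $X$. It implies that $V_I$ has weights at least $-1$. So $V_I(-1)$ has weights at least $1$, and (b) follows.
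\end{proof}

The last paragraph applies to any admissible $X$ that satisfies the monodromy-weight conjecture.

We now put the result in the form of \cite[Theorem~6.11]{Scholbach}. A variety $X$ of abelian type has algebraic K\"unneth projectors. By Kimura's nilpotence theorem \cite{Kimura} they lift to orthogonal projectors $\pi_j$ of $\M(X)$. This gives $\M(X)=\bigoplus_j\h^j(X)[-j]$, where each $\h^j(X)$ is mixed and of abelian type.

\begin{corollary}
For $X$ smooth, projective and of abelian type,
\[\HH^0(\OF,\eta_{!*}\h^{i-1}(X)(n)[1])=\begin{cases}\pi_{i-1}\HH^i(X,n)_\OF&i<2n,\\ \pi_{2n-1}\CH^n(X)_{\Q,\mathrm{hom}}&i=2n.\end{cases}\]
Moreover, for $i<2n$ all of $(1-\pi_{i-1})\HH^i(X,n)$ is integral.
\end{corollary}

\begin{proof}
By Theorem \ref{mixed} the left hand side is $\pi_{i-1}\HH^i_f(X,n)$. For $i<2n$, the classes killed by $\pi_{i-1}$ have zero Abel--Jacobi class, so they are finite. Now apply Theorem \ref{models}.
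\end{proof}

The projector $\pi_{i-1}$ does not appear in \cite{Scholbach}, because the axioms there force it to act as the identity on these groups. That is a vanishing conjecture for motivic cohomology over $F$, which we neither use nor prove.

\subsection{A converse}

A motive is \emph{Schur-finite} if some Schur functor annihilates it. Schur-finite motives form a thick tensor subcategory of $\DMgm$ \cite{Mazza}. A motive is \emph{finite-dimensional} if it is the sum of a motive killed by an exterior power and one killed by a symmetric power \cite{Kimura}. Both properties can be checked after an algebraic extension of the base field. The idea of propagating Schur-finiteness by nearby cycles is due to Ayoub \cite{AyVan}.

\begin{theorem}\label{converse}
Suppose that $\HH_f^{2n-1}(X,n)\subset\HH^{2n-1}(X,n)_\OF$ for all number fields $F$, all smooth projective $X/F$ and all $n$. Then every geometric motive over a finite field is Schur-finite, and every smooth complete intersection over a finite field has a finite-dimensional motive.
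\end{theorem}

\begin{proof}
Fix $p$ and view all number fields inside $\Cp$. The main point is the following claim.

\medskip\noindent
\emph{If $P$ is a Chow motive over a number field $F$ with zero realization, then $\Psi(P^\an)=0$.}
\medskip

Write $P^\vee\otimes P$ as a summand of $\M(X)(n-1)[2n-2]$. By \cite{deJong} we may take $X$ to have a regular projective flat model $\cX$. Let $x\in\HH^{2n-1}(X,n)$ be the product of $\kappa$ with the coevaluation $\one\to P^\vee\otimes P$. It factors through a motive with zero realization, so it lies in $\HH_f^{2n-1}(X,n)$. By assumption it extends to $\cX$. Restricting the extension to the fiber at $\pp$ gives
\[y:\one\to B:=\M(\cX_\pp)(n)[2n-1].\]
By (R1), $x^\an$ factors through $\xi(y)$. By duality, $(\kappa\otimes\mathrm{id}_P)^\an$ factors through $\xi(y)\otimes\mathrm{id}_{P^\an}$.

Let $t$ be the weight complex functor from $\DMgm(\FF)$ to bounded complexes of Chow motives up to homotopy. It is exact and conservative \cite{BonWt}, and it is a monoidal functor of stable $\infty$-categories \cite{Aoki}. Since $\cX_\pp$ is proper, $t(\M(\cX_\pp))$ is represented by a complex in degrees $\ge0$. So $t(B)$ is represented in degrees $\ge1$, and $t(y)=0$.

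By (R2), $t$ induces an exact monoidal functor $\hat t$ from $\Rig$ to the category of pairs $(Q,N)$, where $Q$ is such a complex and $N:Q\to Q\otimes t(\one(-1))$. It satisfies $\hat t\xi=(t(-),0)$. Hence $\hat t$ kills $\xi(y)$, and with it $(\kappa\otimes\mathrm{id}_P)^\an$. Therefore
\begin{equation}\label{split}
\hat t(E_\kappa^\an)\otimes\hat t(P^\an)\cong\hat t(P^\an)\oplus\hat t(P^\an(1)).
\end{equation}

We have $\Psi(E_\kappa^\an)\cong\one\oplus\one(1)$, because $\HH^1(\FF,\one(1))=0$. The only possibly nonzero component of its monodromy is a scalar $\one\to\one(1)(-1)$. This scalar is nonzero. Otherwise $E_\kappa^\an\cong\one\oplus\one(1)$ by (R2), and $\kappa$ would be finite at $(\pp,p)$ by Proposition \ref{HK} and Lemma \ref{criterion}(b).

Write $\hat t(P^\an)=(Q,N)$. The operator $N$ is nilpotent, since $Q$ is bounded and $t(\one(-1))$ sits in degree $-2$. Suppose $Q\ne0$, and let $e\ge1$ be minimal with $N^e=0$. The $e$-th power of the monodromy vanishes on the right hand side of \eqref{split}. On the left hand side it equals $e\,N\otimes N^{e-1}$, which is nonzero. This is a contradiction. So $Q=0$, and the claim follows because $t$ is conservative.

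Now let $X$ be smooth and projective over a number field. Some Schur functor $S_\lambda$ kills its graded cohomology. The claim, applied to $P=S_\lambda\M(X)$, shows that $\Psi(\M(X)^\an)$ is Schur-finite. A smooth projective variety over $\Cp$ is a fiber of a smooth projective family over a smooth $\overline\Q$-variety $T$, and $T(\overline\Q)$ is dense in $T(\Cp)$. By (R3), $\Psi A$ is therefore Schur-finite for every $A\in\Rig$. Since $\Psi\xi=\mathrm{id}$, every object of $\DMgm(\FF)$ is Schur-finite.

Finally, lift the equations of a smooth complete intersection $Y/\FF$ to some $\Op$, and let $X$ be the generic fiber of the lift. The monoidal transformation $\theta$ is invertible on dualizable objects, so $\Psi(\M(X)^\an)\cong\M(Y)$. The motive $\M(X)$ is a sum of powers of the Lefschetz motive and of a Chow motive $P'$ with cohomology in a single degree. A high exterior or symmetric power of $P'$ has zero realization. By the claim, the same power of $\Psi(P'^{\,\an})$ vanishes. Hence $\M(Y)$ is finite-dimensional.
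\end{proof}

\end{document}
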